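\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Fat sub-Riemannian structures of rank $4$]
{Fat sub-Riemannian structures of rank $4$ on closed manifolds of dimension $6$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\bf keywords:} {\it fat sub-bundle, quaternionic contact structure, exotic sphere, $h$-principle}. {\bf MSC 2020}: 53C17, 58A30, 57R15}

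\begin{abstract}
We prove that every formal fat sub-bundle of rank $4$ on a closed manifold of dimension $6$ or $7$ is homotopic to a fat (strongly bracket generating) one. Consequently a closed $7$-manifold has a fat sub-bundle of co-dimension $3$, that is, a quaternionic contact structure, if and only if it is spin. This includes all exotic $7$ spheres and the $7$ torus. The proof concentrates the failure of fatness in copies of one standard hole, and then removes all of them with a singular tube whose boundary does not depend on its length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which closed manifolds carry a geometric structure of a prescribed infinitesimal type? We answer this question for the sub-Riemannian structures modeled on the horizontal sub-bundle of the Hopf bundle $S^7\to S^4$, and for their analogues in dimension $6$.

A sub-bundle $D\subset TM$ is completely non-holonomic of step $2$ if $D+[D,D]=TM$. It is {\it fat}, or {\it strongly bracket generating}, if already $D+[X,D]=TM$ for every nowhere vanishing local section $X$ of $D$. The notion goes back to Weinstein's fat bundles \cite{We}. It excludes abnormal curves, and it is a standard hypothesis in the study of sub-Riemannian geodesics (see \cite{St,Mo}).

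In co-dimension one the fat sub-bundles are the contact structures. Their existence on a closed manifold is obstructed only by the topology of the tangent bundle. This was proved in dimension $5$ by Casals, Pancholi and Presas \cite{CPP} and in all dimensions by Borman, Eliashberg and Murphy \cite{BEM}.

In higher co-dimension, Bauer, Furutani and Iwasaki \cite{BFI} found a step $2$ sub-bundle of co-dimension $3$ on the Gromoll-Meyer sphere and asked about the other exotic $7$ spheres. Mart\'inez-Aguinaga and del Pino \cite{MP1} then proved the $h$-principle for step $2$ sub-bundles by convex integration, and Disney \cite{Di} deduced that every spin $7$-manifold has one of co-dimension $3$. These methods do not give fatness, which is not an ample condition. Gromov's $h$-principle produces fat sub-bundles on open manifolds \cite{Gr,EM}, but the familiar closed examples come from special geometry, such as nilmanifolds, complex contact manifolds and $3$-Sasakian manifolds. In \cite{MP1} the complete $h$-principle is conjectured to fail for fat sub-bundles of rank $4$ in dimension $6$. Fern\'andez, del Pino and Zhou \cite{FPZ} found rigidity for submanifolds in co-dimension $2$, and asked whether a flexible class of fat sub-bundles exists on closed manifolds.

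In this paper we solve the existence problem in rank $4$, where the co-dimension of a fat sub-bundle is at most $3$. We show that in co-dimensions $2$ and $3$ {\it every formal fat sub-bundle on a closed manifold is homotopic to a fat one} (Theorem \ref{main}). In particular, {\it a closed $7$-manifold has a fat sub-bundle of co-dimension $3$ if and only if it is spin}. These sub-bundles are the quaternionic contact structures of Biquard \cite{Bi} in dimension $7$, without the additional integrability condition of Duchemin \cite{Du}.

In $\S 2$ we reduce the problem, in three steps, to filling finitely many copies of a standard hole. In $\S 3$ we construct a singular tube of arbitrary length. The main theorem is stated in $\S 4$ and proved in $\S 5$, by passing one such tube through all the holes.

The plan of absorbing universal holes by a piece implanted in advance is that of \cite{BEM}. There it is carried out with contact transformations, whereas our sub-bundles have no Darboux theorem and in general no symmetries. The substitute is Proposition \ref{tube}, which rests on a reduction of Gibbons-Hawking type \cite{GH} to a linear problem in $\R^3$.

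\section{Fat sub-bundles and standard holes}

Throughout, $M$ is closed of dimension $4+c$ with $c\in\{2,3\}$. Locally a rank $4$ sub-bundle is $D=\ker\alpha$ with an $\R^c$-valued one form $\alpha$. It is fat if and only if $\xi\cdot d\alpha|_D$ is non-degenerate for all $\xi\in\R^c\setminus0$, that is, if the quadratic form $Q$ given by
\begin{equation}\label{Q}
\alpha_1\wedge\dots\wedge\alpha_c\wedge(\xi\cdot d\alpha)^2=Q(\xi)\,\vol
\end{equation}
is definite. We then call $\alpha$ fat as well.

\begin{defn}
A {\it formal fat sub-bundle} is a pair $(D,\omega)$, where $\omega:\Lambda^2D\to TM/D$ is a bundle map such that $\xi\circ\omega$ is non-degenerate for all non-zero $\xi\in(TM/D)^*$. It is {\it genuine} where $\omega$ is the curvature $d\alpha|_D$.
\end{defn}

At a point, $\omega$ amounts to a definite $c$-dimensional subspace of $\Lambda^2D^*$, on which the wedge product has signature $(3,3)$. So all such $\omega$ are isomorphic. For $c=3$ the automorphism group is $\R_+\times SO(4)$. For $c=2$ it has two components: $GL(2,\C)$, and the anti-linear maps, which reverse the orientation of $D\oplus TM/D$.

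We shall use a simple case of Gromov's local flexibility lemma (cf. \cite{Gr,BH}).

\begin{lem}\label{cut}
Let $\alpha^s$, $0\le s\le1$, be a smooth family of fat forms near a compact set $K$, with $\partial_s\alpha^s=0$ at the points of $K$. Then there is a function $0\le\chi\le1$, supported in any given neighborhood of $K$ and equal to $1$ near $K$, such that $\alpha^{s\chi}$ is fat for all $s$.
\end{lem}

\begin{proof}
Take a logarithmic cut-off with $|d\chi|\le\varepsilon/\mathrm{dist}(\cdot,K)$. Since $\partial_s\alpha^s=O(\mathrm{dist}(\cdot,K))$, the term of $d(\alpha^{s\chi})$ which contains $d\chi$ is $O(\varepsilon)$.
\end{proof}

\subsection{First step : The flat model and a singular deformation}

Put $V=\C$, $\pr=\mathrm{id}$ if $c=3$, and $V=\R$, $\pr=\mathrm{Re}$ if $c=2$. We use the coordinates
\[
y=(z,w)\in\R\times V,\qquad v=(q,\zeta)\in\C^2,\qquad q=q_1+iq_2,\quad\zeta=\zeta_1+i\zeta_2=re^{i\varphi},
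\]
and write $p=(y,q)$, $dq_{12}=dq_1\wedge dq_2$ and $d\zeta_{12}=d\zeta_1\wedge d\zeta_2$. The {\it flat} sub-bundle is the kernel of
\[
\alpha^{\st}=\big(\lambda+\tfrac12r^2d\varphi,\ dw+\pr(\zeta\,dq)\big),\qquad \lambda=dz+\tfrac12(q_1dq_2-q_2dq_1).
\]
We have $\alpha^{\st}=dy+B(v,dv)$ with $B$ bilinear. This form is left invariant for the product $(y,v)(y',v')=(y+y'-B(v,v'),v+v')$ and is homogeneous under the dilations $\Delta_\varepsilon(y,v)=(\varepsilon^2y,\varepsilon v)$.

Let $X_1=\partial_{q_1}+\frac12q_2\partial_z$, $X_2=\partial_{q_2}-\frac12q_1\partial_z$ and $X=X_1+iX_2$. For a real function $f(p,r)$ we put
\[
\alpha[f]=\big(\lambda+f\,d\varphi,\ dw+\pr(\zeta\vartheta)\big),\qquad \vartheta=\vartheta_1+i\vartheta_2=dq+i(Xf)\,d\varphi .
\]
Thus $\alpha[r^2/2]=\alpha^{\st}$. We call $f$ {\it small} if $f_w$, $Xf_w$ and all $X_aX_bf$ are bounded by a constant $\varepsilon_0\le1/8$, which is fixed in the next proof.

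\begin{lem}\label{strut}
\textup{(i)} If $f$ is small and $\sigma=f_r/r$ satisfies $\sigma\ge1$ and $r^2|X\sigma|^2\le\sigma$, then $\alpha[f]$ is fat for $r>0$.

\textup{(ii)} This applies to $f=r^2/2-\beta(r)k-(1-\beta(r))\tilde k$, whenever $k\le\tilde k$ are small functions defined for all $p$, $0\le\beta\le1$ and $0\le r\beta'\le1$.
\end{lem}

\begin{proof}
(i) On $\ker\alpha[f]$ the forms $\vartheta_1,\vartheta_2,d\zeta_1,d\zeta_2$ are a coframe, and for every function $g(p,r)$
\begin{align*}
dg\wedge d\varphi&=\big(X_1g\,\vartheta_1+X_2g\,\vartheta_2-g_w\cdot\pr(\zeta\vartheta)+g_r\,dr\big)\wedge d\varphi,\\
dq_{12}&=\vartheta_1\wedge\vartheta_2-(X_1f\,\vartheta_1+X_2f\,\vartheta_2)\wedge d\varphi .
\end{align*}
Hence
\[
d\alpha[f]=\big(\vartheta_1\wedge\vartheta_2+\sigma\,d\zeta_{12},\ \pr(d\zeta\wedge\vartheta+i\zeta(X\sigma)\,d\zeta_{12})\big)+\sum_aO(\varepsilon_0)\,\vartheta_a\wedge r\,d\varphi .
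\]
For $\xi=(\xi_0,\xi')$, the number $Q(\xi)$ is therefore proportional to
\[
\sigma\xi_0^2+\xi_0\,\xi'\cdot\pr(i\zeta X\sigma)+|\xi'|^2+O(\varepsilon_0)|\xi|^2\ \ge\ \big(\tfrac12-O(\varepsilon_0)\big)|\xi|^2 .
\]

(ii) The function $g=\tilde k-k$ is non-negative, and its second derivative along the flow of any unit combination of $X_1,X_2$ is at most $4\varepsilon_0$. By Taylor's formula $|Xg|^2\le8\varepsilon_0g\le g$. Now $\sigma=1+\beta'g/r$ and $r^2|X\sigma|^2\le\beta'^2g\le\beta'g/r$.
\end{proof}

So $\alpha[r^2/2-k]$ is fat outside its singular set $\supp k\times\{\zeta=0\}$, and $k$ can be increased as $r$ decreases.

\subsection{Second step : A defect of rank one}

Let $t$ be a function on a ball. We call $\alpha$ {\it admissible} if $\alpha_1\wedge\dots\wedge\alpha_c\wedge dt\ne0$ and $d\alpha_1,\dots,d\alpha_c$ are linearly independent on the $3$-planes $E=\ker\alpha\cap\ker dt$. Then there are one forms $e_i$ with
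\begin{equation}\label{ei}
\alpha_1\wedge\dots\wedge\alpha_c\wedge dt\wedge e_i\wedge d\alpha_j=\tfrac12\delta_{ij}\,\vol .
\end{equation}
If $d\alpha$ is replaced by $\omega=d\alpha+dt\wedge\gamma$ in (\ref{Q}), then $Q$ depends affinely on $\gamma$. By (\ref{ei}), the $\gamma$ which make it positive form a non-empty convex set. We say that these pairs $(\ker\alpha,\omega)$ are {\it associated} with $\alpha$. A homotopy of admissible forms is covered by a homotopy of associated pairs, and we may take $\gamma=0$ near any closed set on which $Q>0$.

\begin{lem}\label{rankone}
Let $(D,\omega)$ be genuine near a closed set $A$. After a homotopy relative to $A$, it is genuine outside compact subsets of finitely many disjoint open balls in $M\setminus A$. On each ball it is associated with an admissible form for which
\begin{equation}\label{defect}
Q(\xi)=Q^+(\xi)-(\xi\cdot n)^2,\qquad Q^+>0,\qquad(\xi\cdot n)^2\le5\,Q^+(\xi),
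\end{equation}
where $n$ is a smooth $\R^c$-valued function with compact support.
\end{lem}

\begin{proof}
Triangulate $M$ so finely that the simplices meeting $A$ lie in the genuine part, and that near each simplex some coordinate $t$ has $dt|_D\ne0$. By the relative holonomic approximation theorem \cite[Ch.~3]{EM}, a $C^0$-small change of $(D,\omega)$ makes it genuine near a $C^0$-small deformation of the co-dimension one skeleton. So it suffices to treat one closed ball, relative to its boundary, on which $D=\ker\alpha$ and $dt|_D\ne0$. We orient it so that the quadratic form of $\omega$ is positive.

A non-degenerate two form on $D$ does not vanish on $E$. Hence $(\alpha,\omega)$ is a formal solution of the open relation ``$\alpha$ is admissible''. This relation is ample (cf. \cite{MP1}). Indeed, in the principal subspace of a covector $\tau$, the forms $d\alpha_i$ change by arbitrary $\tau\wedge b_i$. If $\tau|_E=0$, nothing changes on $E$. Otherwise two columns of the $c\times3$ matrix of $d\alpha|_E$ are arbitrary and the third is fixed. The set where the rank is $c$ is then empty, or the complement of a subspace of co-dimension $2$, or the product of $GL(2,\R)$ with an affine space. In all cases each component has the whole principal subspace as its convex hull. By Gromov's convex integration theorem \cite[Ch.~18]{EM}, $(\alpha,\omega)$ is homotopic to an admissible form through formal solutions, relative to the boundary. The convexity in $\gamma$ lifts this to a homotopy of formal fat sub-bundles.

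Now let $\alpha$ be admissible, with $Q>0$ near the boundary. Choose a function $\Lambda$, compactly supported in the interior, with $Q+\Lambda^2|\xi|^2/10>0$. Choose $1$-periodic functions $b_1,\dots,b_c$ with disjoint supports, $b_i^2\le4$ and $\int_0^1b_i^2=1$, and periodic functions $\phi_i$ with $\phi_i'=1-b_i^2$. Add $\varepsilon\Lambda^2\phi_i(t/\varepsilon)e_i$ to $\alpha_i$. For small $\varepsilon$ the linear homotopy is admissible, and by (\ref{ei}) the new quadratic form is
\[
Q+\Lambda^2|\xi|^2+O(\varepsilon)-(\xi\cdot n)^2,\qquad n_i=\Lambda\,b_i(t/\varepsilon).
\]
Since $(\xi\cdot n)^2\le4\Lambda^2|\xi|^2\le\frac{40}9(Q+\Lambda^2|\xi|^2)$, we obtain (\ref{defect}).
\end{proof}

\subsection{Third step : Standard holes}

A constant is called {\it absolute} if it depends only on $c$. The proof below determines absolute constants $\rho_0$ and $C_1$. We fix a function $k_1\ge0$ with compact support in $[0,50)$ and $k_1\ge C_1>0$ on $[0,41]$, and a function $0\le\chi_0\le1$ with compact support in $[0,10)$ and $\chi_0=1$ on $[0,9]$. For small $\delta>0$ put
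\begin{gather*}
k_0=\delta^2k_1,\qquad k(p)=k_0(|q|^2/2)\,\chi_0(|y|),\qquad\delta_1=\rho_0\delta/2,\\
N_j=\{|q|\le j,\ |y|\le j,\ r\le\delta_1\},\qquad S=\supp k\times\{r\le\delta_1\}\subset N_{10}.
\end{gather*}
Let $\beta_0$ be a fixed function of $r/\delta_1$, equal to $0$ near $r=0$ and to $1$ for $r\ge\delta_1/2$.

\begin{defn}
A {\it hole of strength} $\kappa\in[0,1]$ is a chart $N_{15}$ in which a formal fat sub-bundle is associated with $\alpha[r^2/2-\kappa k\beta_0]$, where $t=\zeta_1$ and $\gamma$ is supported in $\Int N_{10}$. It is {\it standard} if $\kappa=1$.
\end{defn}

These forms are admissible by (\ref{approx}) below. They are flat outside $S$, and fat for $r\ge\delta_1/2$ by Lemma \ref{strut}.

\begin{prop}\label{holes}
The following holds for all $\delta$ below an absolute constant. Every formal fat sub-bundle which is genuine near a closed set $A$ is homotopic, relative to $A$, to one which is genuine except in finitely many disjoint standard holes in $M\setminus A$.
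\end{prop}

\begin{proof}
We work in one ball of Lemma \ref{rankone}. All changes of $\alpha$ will be through admissible forms.

\smallskip
{\it Adapted charts.} Put $\sigma_0=10\big(1-\max_\xi(\xi\cdot n)^2/Q^+(\xi)\big)\ge-40$ and $Z=\{\sigma_0\le5\}$. The set $Z$ is compact, and $\alpha$ is fat outside it. Let $\eta=dt\wedge\sum n_ie_i$ and $\omega^+=d\alpha+\eta\,n$, restricted to $D$. The quadratic form of $\omega^+$ is $Q^+$. At $x\in Z$ there are frames of $D_x$ and of $\R^c$ in which $dt=d\zeta_1$, $n$ points along $\partial_z$, and
\[
\omega^+=\big(dq_{12}+10\,d\zeta_{12},\,\pr(d\zeta\wedge dq)\big),\qquad d\alpha=\big(dq_{12}+\sigma_0\,d\zeta_{12},\,\pr(d\zeta\wedge dq)\big).
\]
For $c=3$ we normalize $\omega^+$, and then $n$ and $dt$ by $\R_+\times SO(4)$. By (\ref{ei}) we have $\eta\wedge d\zeta\wedge dq=0$, so $\eta$ is a multiple of $d\zeta_{12}$. For $c=2$, the orthogonal complement of $\eta$ and $\omega^+$ in $\Lambda^2D^*$ has signature $(1,2)$. Its positive lines form a disc, so we can choose one continuously over $Z$. We proceed as for $c=3$, requiring that $\mathrm{Im}(d\zeta\wedge dq)$ spans this line. In both cases two such frames at $x$ differ by a simultaneous rotation of $q$ and $w$.

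A linear change of coordinates, followed by adding to $y$ a quadratic function of $v$, gives a chart centered at $x$ with $\zeta_1=t-t(x)$ in which
\begin{equation}\label{blowup}
\varepsilon^{-2}\Delta_\varepsilon^*\alpha=\big(\lambda+\sigma_0(x)\,\zeta_1d\zeta_2,\ dw+\pr(\zeta\,dq)\big)+o(1)\qquad(\varepsilon\to0).
\end{equation}
Here and below $o(1)$ refers to $C^\infty$-convergence on bounded sets, uniformly in $x\in Z$. From now on we use the charts rescaled by $\Delta_\varepsilon$, and denote their Euclidean balls by $B_x(\rho)$.

Suppose that $B_x(100)$ meets $B_{x'}(100)$. Before rescaling, the transition map has bounded derivatives, and its derivative $\partial y/\partial v$ at the origin is $O(\varepsilon)$, since the $v$-plane there is $D$. By Taylor's formula the rescaled transition maps subconverge as $\varepsilon\to0$. A limit has the form $(y,v)\mapsto(R'y+P(v),v_0+Rv)$, where $(R,R')$ relates two of our frames at one point and $P$ is a polynomial. It preserves the kernel of the limit form in (\ref{blowup}), which determines $P$ up to a constant. So it is a rotation followed by a left translation of the corresponding group, by an element of absolutely bounded size. Thus, up to $o(1)$, the transition maps are affine and volume preserving, have an absolute Lipschitz bound, and act on $\zeta$ by translation.

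Choose a maximal family of disjoint balls $B_{x_j}(\rho_1)$, $x_j\in Z$, with a small absolute $\rho_1$. Then the balls $B_{x_j}(1)$ cover $Z$. By comparing volumes, each $B_{x_j}(100)$ meets fewer than $m$ of the others, with $m$ absolute. So we can assign colors $l(j)\in\{1,\dots,m\}$ such that balls $B_{x_j}(100)$ of equal color are disjoint.

\smallskip
{\it Concentration of the defect.} Put $\rho_0=1/(10m)$ and $\rho=\rho_0\delta$. Let $\mu^l=\mu^l_1d\zeta_1+\mu^l_2d\zeta_2$ be a $\Z^2$-periodic form on the plane with $d\mu^l\ge50\,d\zeta_{12}$ outside the discs of radius $\rho_0$ about the points $(l/m,0)+\Z^2$. Fix a cut-off function $\chi$ supported in $B(2)$ and equal to $1$ on $B(1)$. For each $j$ we add, in the $j$-th chart,
\[
\delta\,\chi\sum_a\mu^{l(j)}_a\Big(\frac{\zeta+t(x_j)/\varepsilon}{\delta}\Big)\,d\zeta_a
\]
to the first component of (\ref{blowup}). For fixed $\delta$, the resulting form on any $B_{x_j}(100)$ is $(\lambda+\mu,\,dw+\pr(\zeta dq))+o(1)$, where $\mu$ is a combination of $d\zeta_1$ and $d\zeta_2$. Writing $d_\zeta\mu=\sigma\,d\zeta_{12}$, we have
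\begin{equation}\label{approx}
d\alpha=\big(dq_{12}+\sigma\,d\zeta_{12},\ \pr(d\zeta\wedge dq)\big)+O(\delta)+o(1),
\end{equation}
with absolute bounds on $\sigma$ and in $O(\delta)$. Such a form is admissible, and it is fat where $\sigma\ge1$.

Call a {\it core} the part of the $j$-th support of $\chi$ lying over one exceptional disc of the $j$-th term. Outside the cores $\sigma\ge2$: on $Z$ we have $\sigma\ge-40+50$ and off $Z$ we have $\sigma\ge5$, up to $O(\delta)+o(1)$.

Given a core, move the center $\zeta^*$ of its disc to the origin by the left translation
\[
\zeta'=\zeta-\zeta^*,\qquad w'=w+\pr(\zeta^*q),\qquad z'=z+\sigma_0\zeta_1^*\zeta_2' ,
\]
and drop the primes. As $|\zeta^*|\le3$, the core lies in $\{|q|,|y|\le9,\ r\le\rho\}$, and the box $\Pi=\{|q|,|y|\le17,\ r\le3\rho\}$ lies in $B_{x_j}(100)$. These boxes are pairwise disjoint. This is clear for equal colors, and boxes of different colors have disjoint ranges of $t$.

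\smallskip
{\it Normal form.} Let $\mathcal O_i$ denote the combinations of $d\zeta_1,d\zeta_2$ with coefficients $\delta^ig(p,\zeta/\delta)$, where the derivatives of $g$ up to a fixed high order have absolute bounds. On $\Pi$ we have $\mu\in\mathcal O_1$. Formula (\ref{approx}) persists if we change $\mu$ within $\mathcal O_1$ and add an element of $\mathcal O_2$ to the second component.

Take a fixed cut-off function $\psi(p,\zeta/\delta)$, supported in $\Int\Pi$ and equal to $1$ on $\Pi'=\{|q|,|y|\le16,\ r\le\rho\}$. The function $I(p)=\int\psi\,(\sigma-1)\,d\zeta_{12}$ is non-negative unless $|q|,|y|\le9$, and $I\ge-2\pi C_1\delta^2$ with an absolute $C_1$. Hence $I+2\pi k\ge0$. Let $b(\zeta)\ge0$ be a rescaled bump function of integral $1$, supported in $\rho<r<2\rho$, and put
\[
\sigma'=(1-\psi)\sigma+\psi+(I+2\pi k)\,b-k\beta_0'/r .
\]
Then $\sigma'-\sigma$ has compact support in $\Int\Pi$ and integral zero over each $\zeta$-disc. By the Poincar\'e lemma with compact supports, we can change $\mu$ within $\mathcal O_1$ so that $\sigma$ becomes $\sigma'$. Note that $\sigma'\ge1$ outside $S\cap\{r\le\delta_1/2\}$.

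Let $f=r^2/2-k\beta_0$. On $\Pi'$ we have $\sigma'=f_r/r$, so $\mu-f\,d\varphi=d_\zeta h$ with $h(p,0)=0$. Take a fixed cut-off function $\psi'(p,\zeta/\delta)$, supported in $\Pi'$ and equal to $1$ near $N_{15}$. We subtract $d_\zeta(\psi'h)\in\mathcal O_1$ from $\mu$, which does not change $\sigma'$. We add $\psi'\pr(i\zeta Xf)\,d\varphi\in\mathcal O_2$ to the second component, and multiply the error term $o(1)$ by $1-\psi'$. The new form equals $\alpha[f]$ on $N_{15}$. If first $\delta$ and then $\varepsilon$ is small, it is fat on the rest of $\Pi$ by (\ref{approx}).
\end{proof}

The number of holes depends on $(D,\omega)$, but their shape does not.

\section{A singular tube of arbitrary length}

Let $0\le\chi_1\le1$ vanish for $z\le-1$ and equal $1$ for $z\ge0$. For $L\ge6$ we put
\[
k_L=k_0(|q|^2/2)\,\chi_1(z)\,\chi_1(L-z),\qquad D_L=\ker\alpha[r^2/2-k_L].
\]
We now fix $\delta$ once and for all. We take it so small that Proposition \ref{holes} holds, that $k$ and all $k_L$ are small, and that $a+k_0(a)$ and $a(1+k_0'(a))^2$ have positive derivatives.

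Let $T$ be the torus $V/30\,\Z^{c-1}$. For an arbitrary $\delta_2>0$ we regard $D_L$ as a singular sub-bundle on
\[
\T=\R\times T\times\{|q|\le10,\ r\le\delta_2\}\ \supset\ \T'=\R\times T\times\{|q|<10,\ r<\delta_2/10\}.
\]

\begin{prop}\label{tube}
There are compact domains $C\subset\hat C\subset\T'\cap\{-2\le z\le8\}$ with corners, each with connected interior and with a face in $\{z=-2\}$, and a continuous family of fat sub-bundles $E_L$, $L\ge6$, on $\T\setminus\Int C$ such that:
\begin{itemize}
\item[(a)] $E_L=D_L$ outside a compact subset of $\T'\cap\{-2\le z<L+3\}$.
\item[(b)] $E_L=E_6$ near $\partial C$ and for $z\le0$.
\item[(c)] $\T\setminus\Int C$ deformation retracts onto $\T\setminus\Int\hat C$. On this set $D_6$ is non-singular and equal to $E_6$.
\end{itemize}
\end{prop}

\begin{proof}
We treat $c=3$. The sub-bundles and the maps $j_L$ below are invariant under translations of $w$. Dividing by the translations of $\mathrm{Im}\,w$, that is, dropping the last component of all forms, gives those for $c=2$.

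\smallskip
{\it Reduction to $\R^3$.} Consider the range $0\le z\le L$ and write $q=\sqrt{2a}\,e^{i\theta}$. Let $K$ generate the circle action $(e^{is}q,e^{-is}\zeta)$. The form $(\alpha_0,\alpha')=\alpha[r^2/2-k_0(a)]$ is invariant under $K$ and under translations of $y$, and its value on $K$ is
\[
(h,b)=\big(a+k_0(a)-r^2/2,\ \ i(1+k_0'(a))\,q\zeta\big).
\]
By the choice of $\delta$, the map $(h,b)$ induces a homeomorphism $\C^2/S^1\to\R\times\C$, which is a diffeomorphism away from the fixed point. Choose $a_0<50$ with $\supp k_0\subset[0,a_0)$. The singular set lies in the disc $\{r=0,\ a\le a_0\}$, near which $h>0$. There we replace the defining form by
\[
\tilde\alpha=(\alpha_0/h,\ \alpha'-b\,\alpha_0/h),
\]
which is a connection form for the group $S^1\times T$. We put $x=z$, and use the flow of $\partial_z-K/a_0$ to identify the slices $\{x=\text{const}\}$. Then
\begin{equation}\label{GH}
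\tilde\alpha=A+u\,dx,\qquad u=\Big(\frac1h-\frac1{a_0},\,-\frac bh\Big)\in\R^3 .
\end{equation}
We use $u$ as a coordinate on the orbit space. The disc becomes a segment $I$ of the non-negative $u_1$-axis, with one end at $u=0$. Here $A$ is a connection on a principal $S^1\times T$-bundle $P$ over $U\setminus I$, where $U$ is a compact convex neighborhood of $I$ with smooth boundary. We take $U$ so thin that its preimage $T\times W$ in the slice lies in $\T'\cap\{h>0\}$.

Call an $\R^3$-valued two form $F$ {\it positive} if $(\xi\cdot du)\wedge(\xi\cdot F)>0$ for all $\xi\ne0$. This is a convex condition. Since $d\tilde\alpha=dA+du\wedge dx$, a form (\ref{GH}) is fat if and only if $F=dA$ is positive for one of the orientations of $\R^3$.

\smallskip
{\it Shrinking the segment to a point.} Near the disc, $u$ maps the half space $H=\{w=0,\ \varphi=0,\ r>0\}$ diffeomorphically onto the complement of $I$ and the negative $u_1$-axis. We orient $\R^3$ by $dr\wedge da\wedge d\theta$. On $H$ we have
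\[
A=\Big(\frac ah\,d\theta,\ r\,dq-\frac{ab}h\,d\theta\Big),\qquad du_1\wedge dA_1=\frac r{h^3}\,dr\wedge da\wedge d\theta .
\]
So $F$ is positive. The form $A|_H$ is smooth up to $r=0$. For a compactly supported one form $\eta$ near $U$, Stokes' theorem gives
\[
\int_HA\wedge u^*d\eta=\int F\wedge\eta+2\pi\,\mathbf e\int_\ell\frac ah\,\eta,\qquad \mathbf e=(1,0,0),
\]
where $\ell$ is the union of $I$ and the negative axis, oriented by increasing $u_1$. To check the sign, note that $\partial H$ is oriented by $-da\wedge d\theta$ and that $u_1$ decreases with $a$. The right hand side is thus a closed current. On the negative axis, and on $\ell$ near $u=0$, we have $a/h=1$. Therefore
\[
\hat F=F+2\pi\,\frac ah\,\mathbf e\otimes[I]
\]
is a current which is closed away from $u=0$. The key point is that its singular part is non-negative: it contributes the measure $2\pi(a/h)\xi_1^2\,du_1$ on $I$ to $(\xi\cdot du)\wedge(\xi\cdot\hat F)$.

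Let $g\in GL^+(3,\R)$ act both on $u$ and on the values of $\hat F$. This preserves positivity. Average $\hat F$ with a smooth probability density on this group, supported near the identity and with mean equal to the identity matrix. The group is transitive on $\R^3\setminus0$, so the average $F'$ is a smooth, closed, positive form on $U\setminus0$. Near $\partial U$ it is $C^\infty$-close to $F$ and has the same period. After cutting off a small primitive of $F'-F$, we may assume that $F'=F$ near $\partial U$.

The form $F$ extends smoothly and positively across $u=0$, because $k_0$ vanishes near $a_0$. Hence near $0$
\[
F'=d\beta+\varrho(\hat u)\,\hat u\,\vol_{S^2},\qquad\hat u=u/|u|,
\]
where $\beta$ is smooth, $\beta(0)=0$, $d\beta$ is positive and $\varrho\ge0$. The last term is the average of the rays $2\pi\,g\mathbf e\otimes[\R_+g\mathbf e]$. As $d(u\times du)$ is positive, the cut-off of Lemma \ref{cut} allows us to assume that $\beta=u\times du$ for $|u|\le3r_1$, with some $r_1>0$.

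Extend $(P,A)$ from a collar of $\partial U$ to a bundle $P'$ over $U\setminus0$ with a connection $A'$ of curvature $F'$. A diffeomorphism $U\setminus0\cong U\setminus I$ which is the identity near $\partial U$ lifts to an isomorphism $P'\cong P$ with the same property. From now on we identify these bundles, and $u$ is the coordinate of $P'$. For $0<|u|\le3r_1$ the new fat form $A'+u\,dx$ is
\begin{equation}\label{cone}
A_0+u\,dx+g\,\hat u\times d\hat u,\qquad dA_0=\varrho\,\hat u\,\vol_{S^2},
\end{equation}
with $g=|u|^2$. Since $dA_0$ vanishes on the radial direction, radial parallel transport lifts the scalings of $u$ to maps preserving $A_0$.

\smallskip
{\it Stretching.} The form (\ref{cone}) is fat for {\it every} function $g(s,x)$, $s=|u|$, with $g>0$ and $g_s>0$. Indeed, in an oriented orthonormal basis starting with $\hat u$, the coefficients of $\wedge\,dx$ in its differential are
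\[
du_1,\qquad du_2+\frac{g_x}s\,du_3,\qquad du_3-\frac{g_x}s\,du_2,
\]
and the remaining parts are
\[
\frac{\varrho+2g}{s^2}\,du_2\wedge du_3,\qquad\frac{g_s}s\,du_3\wedge du_1,\qquad\frac{g_s}s\,du_1\wedge du_2 .
\]
The terms with $g_x$ cancel in $Q$, which is proportional to
\[
s^{-2}(\varrho+2g)\,\xi_1^2+s^{-1}g_s\,(\xi_2^2+\xi_3^2).
\]

Choose functions $\phi_L$, smooth in $L$, with $\phi_L'\ge1$, $\phi_L(x)=x$ for $x\le2$ and $\phi_L(x)=x+L-6$ for $x\ge4$. Choose $g_L>0$ with $\partial_sg_L>0$, equal to $s^2$ near $s=3r_1$ and wherever $\phi_L'=1$, such that
\[
g_L(s,\phi_L(x))=\phi_L'(x)^2s^2\qquad\text{for}\quad s\le2r_1/\phi_L'(x).
\]
This is possible since $(2r_1)^2<(3r_1)^2$. The radial lift of
\begin{equation}\label{j}
(x,u)\longmapsto\big(\phi_L(x),\ u/\phi_L'(x)\big)
\end{equation}
preserves $A_0$, $u\,dx$ and $\hat u\times d\hat u$. So for $|u|\le2r_1$ it pulls back the form (\ref{cone}) with $g=g_L$ to the one with $g=s^2$.

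Let $T\times W_1\subset T\times W$ be the union of the part over the singular disc and the part $0<|u|\le r_1$ of $P'$. We put
\[
\hat C=[-2,8]\times T\times W,\qquad C=\big(([-2,1]\cup[5,8])\times T\times W\big)\cup\big([1,5]\times T\times W_1\big).
\]
Define embeddings $j_L$ of a neighborhood of $\partial C$ as the identity for $x\le2$, by (\ref{j}) for $2\le x\le4$, and as the translation of $x$ by $L-6$ for $x\ge4$. Outside $j_L(\partial C)$ let $D'_L$ be the following fat sub-bundle. On $[1,L-1]\times T\times W$ it is given by $A'+u\,dx$, with $g=g_L$ in (\ref{cone}). Elsewhere it is $D_L$. Then $j_L^*D'_L=D'_6$ near $\partial C$, and $j_6$ is the inclusion. Extend $j_L$ to an isotopy $\Xi_L$ with compact support in $\T'\cap\{0<z<L+3\}$. The sub-bundles $E_L=\Xi_L^*D_L'$ satisfy (a), (b) and (c).
\end{proof}

\section{Fat sub-bundles on closed manifolds}

Our main result is the following.

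\begin{thm}\label{main}
Let $M$ be a closed manifold of dimension $6$ or $7$, and let $A\subset M$ be a closed, possibly empty, set with connected complement. Every formal fat sub-bundle of rank $4$ which is genuine near $A$ is homotopic, relative to $A$, to a fat sub-bundle.
\end{thm}

\begin{cor}
\textup{(i)} A closed $7$-manifold has a fat sub-bundle of co-dimension $3$ if and only if it is orientable and spin. In particular, all $28$ oriented homotopy $7$ spheres and the torus $T^7$ have one.

\textup{(ii)} A closed orientable $6$-manifold has a fat sub-bundle of co-dimension $2$ if and only if $TM\cong E\oplus\Lambda^2_{\C}E$ as real bundles, for some complex bundle $E$ of rank $2$. This holds if $M$ is parallelizable.
\end{cor}

\begin{proof}
By Theorem \ref{main} only formal existence has to be decided.

(i) A formal fat sub-bundle reduces the structure group to $SO(4)$, with $TM\cong D\oplus\Lambda^+D$. Since $w_2(\Lambda^+D)=w_2(D)$, the manifold is spin. Conversely, the structure group of a closed spin $7$-manifold reduces to $SU(2)$ \cite{FKMS}. Then $TM\cong D\oplus\R^3$ with a quaternionic line bundle $D$, whose three K\"ahler forms define $\omega$.

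(ii) The orientation preserving automorphisms of $\omega$ form the group $GL(2,\C)$, which acts on $TM/D$ by the determinant.
\end{proof}

\section{Proof of the main Theorem}

In the flat model let $\tau_x$ be the left translation by the point $x$ of the $q_1$-axis. Every point is uniquely $\tau_x(o)$ with $o\in\{q_1=0\}$. In this section $x$ denotes this coordinate. We write $\|o\|=(|v|^4+|y|^2)^{1/4}$. The {\it chain} is the periodic domain
\[
\Omega=\bigcup_{j\in\Z}\tau_{28j}(N_{13})\ \cup\ \{\|o\|\le r_0\},
\]
where $r_0$ is fixed in Lemma \ref{chain}. It consists of the {\it cells} $\tau_{28j}(N_{13})$, joined by thin {\it links} over the intervals $28j+[13,15]$.

\subsection{A chain through the holes}

For $x_0\in13+28\Z$ let $J=\{x_0\le x\le x_0+1,\ \|o\|\le2r_0\}$.

\begin{lem}\label{chain}
There is $r_0>0$ with the following property. Let $G\subset M$ be compact with connected complement, and let a formal fat sub-bundle be genuine except in finitely many standard holes in $M\setminus G$. Suppose that $G$ contains $J$ in a flat chart, and that the axis leaves $G$ at $x=x_0+1$. Then, after a deformation through fat sub-bundles supported in the genuine part of $\Int J\cup(M\setminus G)$ and near the end point of that axis, there is an embedding
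\[
\Omega\cap\{x_0\le x\le x_1\}\longrightarrow J\cup(M\setminus G)
\]
which is the identity near $x=x_0$. It identifies the part $N_{13}$ of each hole with a cell, and the sub-bundle is flat on the rest of the chain. The number of cells after the last hole is arbitrary.
\end{lem}

\begin{proof}
Join the axis of $J$ and the axes of the successive holes by disjoint embedded horizontal arcs. This is possible because, for a bracket generating sub-bundle in dimension at least $4$, any arc which is horizontal near its ends is homotopic relative to its ends to an embedded horizontal arc \cite[\S 8]{MP2}.

Along each arc choose isomorphisms from the flat curvature to the given one, which send $\partial_{q_1}$ to the tangent vector and agree with the charts at both ends. They exist since the stabilizer of a vector in $\R_+\times SO(4)$ or in $GL(2,\C)$ is connected. For $c=2$ we first make the orientations match, by composing the chart of the hole with its symmetry $(q,w)\mapsto(-q,-w)$ if necessary. Realize these isomorphisms by a tubular neighborhood extending the charts. Along the axis, the given form and $\alpha^{\st}$ then have equal values and equal curvatures. By Lemma \ref{cut}, applied to the linear path, we can make them equal near the axis. Now $J$, the holes and thin tubes around the arcs form a subset of the flat model, in which the holes are translates $\tau_x(N_{15})$.

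It remains to fit $\Omega$ into this subset. For a function $\ell(x)>0$ which is constant near each cell, put
\[
\Phi(\tau_xo)=\tau_{\phi(x)}\Delta_{\ell(x)}o,\qquad\phi'=\ell .
\]
Then $\ell^{-2}\Phi^*\alpha^{\st}=\alpha^{\st}+(\ell'/\ell)\,P(o)\,dx$, where $P$ is a polynomial, homogeneous of degree $2$ under dilations. We cut off the last term within $\|o\|<2r_0$, so that it vanishes near $\|o\|\le r_0$. The derivative of $\ell'/\ell$ does not occur in the differential. After a dilation to $r_0=1$, we see that this is a deformation through fat forms as long as $|\ell'/\ell|\le\Lambda:=c_0/r_0$, with an absolute $c_0>0$.

Starting from $\ell=1$ at $x_0$, or at a cell which is mapped to a hole, let $\log\ell$ decrease at the rate $\Lambda$ on almost all of each link. The image of the first link has length at most $2/\Lambda$, and the $i$-th following cell is scaled by at most $e^{-i\Lambda}$. We fix $r_0$ so small that all these images lie in a piece of $\{\|o\|\le2r_0\}$ of length $1$, and that $\{|x|\le14,\|o\|\le2r_0\}\subset N_{15}$. Thus $\ell$ reaches any prescribed small value inside $J$, or inside the chart of the hole. We keep it constant along the thin tube, and increase it in the same way before the next hole. The total length is matched by choosing the number of periods large and adjusting the small value. After the last hole we let $\ell$ go on decreasing.
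\end{proof}

\subsection{A periodic tube in the chain}

\begin{prop}\label{periodic}
There are numbers $0<\delta_2<\delta_1$ and $L_1\ge30$, a smooth path $D^s$, $0\le s\le1$, of $\tau_{28}$-invariant fat sub-bundles on $\Omega$, and an embedding $\Theta:\T\to\Int\Omega$ such that:
\begin{itemize}
\item[(a)] $D^0$ is flat, and all $D^s$ are flat near $\partial\Omega$ and near $S$.
\item[(b)] $\Theta^*D^1$ is flat, and $\Theta(z+L_1,\cdot)=\tau_{28}\Theta(z,\cdot)$.
\item[(c)] $\Theta$ is the identity for $|y|\le10$, and no other point is mapped to $S$.
\end{itemize}
\end{prop}

\begin{proof}
We work in $\bar\Omega=\Int\Omega/\tau_{28}$. Let $T^c=\R^c/30\,\Z^c$. There is a smooth map $g:T^c\to\bar\Omega$ with $g(y)=(y,0)$ near $|y|\le12$, which avoids $N_{11}$ elsewhere, and for which the $z$-circle goes once around the chain and the $w$-circles do not. Indeed, $\bar\Omega\setminus N_{11}$ is connected, and the sphere $\{|y|=12,\ v=0\}$ is contractible in it: first move $q_1$ to $12$, then shrink $y$.

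We make $g^*\alpha^{\st}$ close to $dy$ by corrugations (cf. the $h$-principle for transverse maps \cite{Bh}). Let $\omega=d\alpha^{\st}$, let $a,b\in\C^2$, and let $\rho$ be a function on $T^c$. For large $N\in\frac{2\pi}{30}\Z$, multiply $g$ on the right by $(-\frac12B(v,v),v)$, where
\[
v=N^{-1/2}\rho(y)\,(a\cos Ny_i+b\sin Ny_i).
\]
This changes $g$ by $O(N^{-1/2})$, and changes $g^*\alpha^{\st}$ by
\[
\tfrac12\omega(v,dv)+O(|v|)=\tfrac12\rho^2\omega(a,b)\,dy_i+O(N^{-1/2}).
\]
Every vector of $\R^c$ has the form $\omega(a,b)$, and every function vanishing near $|y|\le12$ is a difference of squares of two such functions. After finitely many steps we therefore have $g^*\alpha^{\st}=R(y)\,dy$ with a matrix $R$ close to the identity. Since $2c<4+c$, we may assume that $g$ is an embedding.

The map $F(y,v)=g(y)\cdot(0,v)$ is the identity for $|y|\le12$, and it embeds $\mathcal N=N_{11}\cup\{|v|\le\varepsilon\}$ for small $\varepsilon$. Along $v=0$ the forms $R^{-1}F^*\alpha^{\st}$ and $\alpha^{\st}$ agree, and their curvatures are $R^{-1}\omega$ and $\omega$. Lemma \ref{cut}, applied to the linear path, deforms the sub-bundle on $\bar\Omega$ so that its pull-back to $\mathcal N$ is flat, after decreasing $\varepsilon$. Nothing changes for $|y|\le12$.

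Next we squeeze the discs $|q|\le10$ into $\mathcal N$. Choose a function $0<\nu\le1$ on $T^c$ with $\nu=1$ for $|y|\le10$ and $20\sqrt\nu<\varepsilon$ near $|y|\ge11$, such that $L_1=\int_0^{30}\nu^{-1}dz$ does not depend on $w$. Solve $h_z=\nu(h,w)$, $h(0,w)=0$, and put
\[
\Psi(z,w,q,\zeta)=\big(h,\ w,\ \sqrt{h_z}\,q,\ \zeta\big).
\]
This map is the identity for $|y|\le10$. Modulo $L_1$ in $z$, it embeds a neighborhood of $Y=\{\zeta=0,\ |q|\le10\}$ into $\mathcal N$. Since $\Psi^*\lambda=h_z\lambda+h_w\cdot dw$, the pull-back of the flat sub-bundle is the kernel of
\[
\Big(\lambda+h_z^{-1}\big(\tfrac12r^2d\varphi-h_w\cdot\gamma\big),\ dw+\gamma\Big),\qquad\gamma=\pr\big(\zeta\,d(\sqrt{h_z}\,q)\big).
\]
Replacing $h$ by $(1-s)h+sz$ gives a path of $L_1$-periodic fat forms which ends at $\alpha^{\st}$. It is constant at the points of $Y$, and also for $|y|\le10$. A second application of Lemma \ref{cut} makes the pull-back flat near $Y$. We take $\delta_2$ small and let $\Theta$ be the lift of $F\circ\Psi$.
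\end{proof}

We apply Proposition \ref{tube} with this $\delta_2$, and identify $\T$ with $\Theta(\T)$. None of the choices made so far depends on $M$.

\subsection{Final part of the proof}

By periodicity and openness, $D^{s(x)}$ is fat whenever $s:\R\to[0,1]$ has sufficiently small derivative. We call such $s$ {\it slow}. Consider the following data:
\begin{itemize}
\item a number $L\ge6$;
\item a slow, compactly supported $s$, equal to $1$ on $\T\cap\{-3\le z\le L+4\}$;
\item a finite set $\mathcal J$ of integers with $10\le jL_1\le L-10$, and a number $\kappa\in[0,1]$.
\end{itemize}
They define a fat sub-bundle $\mathcal D(s,L,\mathcal J,\kappa)$ on $\Omega\setminus\Int C$, as follows. Start with $D^{s(x)}$. On the copy of $S$ in each cell $j\in\mathcal J$, replace the flat form by $\alpha[r^2/2-\kappa k]$. By Proposition \ref{periodic}, on $\T\cap\{-3\le z\le L+4\}$ we then have the form $\alpha[r^2/2-k_{\mathcal J}]$, where
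\[
k_{\mathcal J}=\kappa\sum_{j\in\mathcal J}k(z-jL_1,w,q)\ \le\ k_L .
\]
By Lemma \ref{strut} (ii), with a fixed $\beta$, we increase $k_{\mathcal J}$ to $k_L$ as $r$ goes from $\delta_2/2$ down to $\delta_2/9$. This gives $D_L$ on that part of $\T'$, and we replace it by $E_L$. The result depends continuously on $s$, $L$ and $\kappa$. For $\kappa=0$ we write $\mathcal D(s,L)$.

\smallskip
{\it The absorbing piece.} Fix $s_0$ such that $\mathcal D(s_0,6)$ is defined and $s_0=1$ on an interval which reaches beyond the maximum $x_*$ of $x$ on $\T\cap\{z\le10\}$. Choose $x_-$ and $x_0\in13+28\mathbb N$ with $\supp s_0\subset(x_-,x_0)$, and put $O=\Omega\cap\{x_-\le x\le x_0\}$. Inside $\T\cap\{z\le-2\}$, take a thin tunnel $\Gamma$ around an arc from the face $z=-2$ of $C$ to the face $x=x_-$ of $O$. Put
\[
G=O\setminus(\Int C\cup\Gamma).
\]

Let $(D,\omega)$ be as in Theorem \ref{main}. After a homotopy it is genuine and flat on a ball in $M\setminus A$. By a dilation we place $O\cup J$ in this ball. Turning on first $s_0$ and then $k_6$ gives a homotopy of fat sub-bundles on $O\setminus\Int\hat C$, constant near $\partial O$, from the flat one to $\mathcal D(s_0,6)$. We extend it to a homotopy of formal fat sub-bundles on $O$. By Proposition \ref{tube} (c), a further homotopy makes $(D,\omega)$ genuine and equal to $\mathcal D(s_0,6)$ near $G$. It is still flat near $J$.

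\smallskip
{\it Removing the holes.} Apply Proposition \ref{holes} relative to $A\cup G\cup J$. Some of the resulting holes may lie in $C$. Because of the tunnel, however, the complement of $A\cup G\cup J$ is connected. So Lemma \ref{chain} continues $G$ to an embedded copy of
\[
G^+=\big(\Omega\cap\{x_-\le x\le x_1\}\big)\setminus(\Int C\cup\Gamma),
\]
which contains the holes as cells $j\in\mathcal J$. Outside $G^+$ and near $\partial G^+$ the pair $(D,\omega)$ is genuine.

Choose $L\ge6$ with $jL_1\le L-10$ for all $j\in\mathcal J$. Choose a slow $s_1$ which is suitable for this $L$ and equals $s_0$ for $x\le x_*$. We may assume that $x_1$ lies beyond its support. We claim that $\mathcal D(s_1,L,\mathcal J,1)$ agrees with $D$ near $\partial G^+$. Near $\partial\Omega$ and near the two end faces, both are flat except on the copies of $S$ in the holes, where both are given by $\alpha[r^2/2-k]$. Near $\partial C$ and along the tunnel, both equal $\mathcal D(s_0,6)$ by Proposition \ref{tube} (b).

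Hence we may replace $(D,\omega)$ on $G^+$ by $\mathcal D(s_1,L,\mathcal J,1)$. The result is a smooth fat sub-bundle on $M$.

\smallskip
{\it The homotopy class.} Let $\mathcal F_\kappa$, $0\le\kappa\le1$, be a path of formal fat sub-bundles on $G^+$ obtained from $\mathcal F_1=(D,\omega)$ by giving the holes strength $\kappa$, with $\mathcal F_0=\mathcal D(s_0,6)$. For each $\kappa$ it agrees near $\partial G^+$ with $\mathcal F'_\kappa=\mathcal D(s_1,L,\mathcal J,\kappa)$. Restriction of formal fat sub-bundles to the boundary is a fibration. So it suffices to show that $\mathcal F_0$ and $\mathcal F'_0$ are homotopic relative to $\partial G^+$. Such a homotopy is given by $\mathcal D((1-t)s_0+ts_1,6)$, $0\le t\le1$, followed by $\mathcal D(s_1,L')$, $6\le L'\le L$. This proves Theorem \ref{main}.\qed

\medskip
Theorem \ref{main} is an existence statement, and it is compatible with the failure of the complete $h$-principle conjectured in \cite{MP1}. We do not know whether two formally homotopic fat sub-bundles which contain the piece $G$ are homotopic through fat sub-bundles. If they are, $G$ defines an overtwisted class in the sense asked for in \cite{FPZ}. The existence problem in rank greater than $4$ is not addressed by our method, which uses that the Pfaffian (\ref{Q}) is a quadratic form.

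\begin{thebibliography}{FKMS}

\bibitem[BH]{BH} C. B\"ar and B. Hanke, {\it Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. {\bf 75} (2022), 1377--1415.

\bibitem[BFI]{BFI} W. Bauer, K. Furutani and C. Iwasaki, {\it A codimension 3 sub-Riemannian structure on the Gromoll-Meyer exotic sphere}, Differential Geom. Appl. {\bf 53} (2017), 114--136.

\bibitem[Bh]{Bh} A. Bhowmick, {\it The $h$-principle for maps transverse to bracket-generating distributions}, arXiv:2205.04323.

\bibitem[Bi]{Bi} O. Biquard, {\it M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque {\bf 265} (2000).

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, {\it Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. {\bf 215} (2015), 281--361.

\bibitem[CPP]{CPP} R. Casals, D. M. Pancholi and F. Presas, {\it Almost contact 5-manifolds are contact}, Ann. of Math. {\bf 182} (2015), 429--490.

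\bibitem[Di]{Di} D. Disney, {\it Step-2 sub-Riemannian structures on spin 7-manifolds and orbifold fibrations}, arXiv:2612.10867.

\bibitem[Du]{Du} D. Duchemin, {\it Quaternionic contact structures in dimension 7}, Ann. Inst. Fourier {\bf 56} (2006), 851--885.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, {\it Introduction to the $h$-principle}, Grad. Stud. Math. {\bf 48}, Amer. Math. Soc., 2002.

\bibitem[FPZ]{FPZ} E. Fern\'andez, \'A. del Pino and W. Zhou, {\it The $h$-principle fails for prelegendrians in corank 2 fat distributions}, arXiv:2511.17780.

\bibitem[FKMS]{FKMS} Th. Friedrich, I. Kath, A. Moroianu and U. Semmelmann, {\it On nearly parallel $G_2$-structures}, J. Geom. Phys. {\bf 23} (1997), 259--286.

\bibitem[GH]{GH} G. W. Gibbons and S. W. Hawking, {\it Gravitational multi-instantons}, Phys. Lett. B {\bf 78} (1978), 430--432.

\bibitem[Gr]{Gr} M. Gromov, {\it Partial differential relations}, Springer, 1986.

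\bibitem[MP1]{MP1} J. Mart\'inez-Aguinaga and \'A. del Pino, {\it Convex integration with avoidance and hyperbolic $(4,6)$ distributions}, arXiv:2112.14632.

\bibitem[MP2]{MP2} J. Mart\'inez-Aguinaga and \'A. del Pino, {\it Classification of tangent and transverse knots in bracket-generating distributions}, arXiv:2210.00582.

\bibitem[Mo]{Mo} R. Montgomery, {\it A tour of subriemannian geometries, their geodesics and applications}, Math. Surveys Monogr. {\bf 91}, Amer. Math. Soc., 2002.

\bibitem[St]{St} R. S. Strichartz, {\it Sub-Riemannian geometry}, J. Differential Geom. {\bf 24} (1986), 221--263.

\bibitem[We]{We} A. Weinstein, {\it Fat bundles and symplectic manifolds}, Adv. Math. {\bf 37} (1980), 239--250.

\end{thebibliography}

\end{document}
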